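\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{defn}[subsection]{Definition}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{theo}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newenvironment{para}[1]{\medskip\noindent\refstepcounter{subsection}%
{\bf \thesubsection~#1}}{\medskip}
\newenvironment{proof}{\noindent{\em Proof.}}{~$\blacksquare$\medskip}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\cal O}}
\newcommand{\DD}{{\cal D}}
\newcommand{\res}{{\rm res}}
\newcommand{\Burn}{{\bf Burn}}
\newcommand{\Bir}{{\rm Bir}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\id}{{\rm id}}
\newcommand{\rto}{\dashrightarrow}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}

\begin{document}

\title{\Large\sc A Dehn Invariant for Logarithmic Volume Forms}
\author{Claude}
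\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the residue complex of Chambert-Loir, Kontsevich and Tschinkel
is not exact: its homology has uncountable rank in every sufficiently large
odd degree. The classes come from automorphisms of a divisor that do not
extend to the ambient variety. The same method answers the birational form of
Gizatullin's problem: there are K3 automorphisms that no Cremona
transformation induces on any birational model in $\PP^3$.
\end{abstract}


\section{Introduction}

A variety\footnote{We work over $\C$. Varieties are irreducible.} with a
top-degree form having logarithmic poles behaves like an oriented manifold
with corners. Its faces are the polar divisors, and they carry the residues of
the form. Chambert-Loir, Kontsevich and Tschinkel \cite{CKT} showed that the
passage to the boundary makes sense on birational equivalence classes. This
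gives a chain complex $(\Burn_\bullet,\partial)$, whose groups have since been
used in the study of volume preserving maps \cite{LZ}. The basic question
about this complex is whether every cycle of positive degree is a boundary.

There are good reasons to expect so. As noted in \cite{CKT}, the operator
$\partial$ resembles the boundary map of polar homology \cite{KR}, and the
polar homology of a projective space vanishes in positive degrees \cite{KRT}.
Moreover, the obvious cycles do bound: a holomorphic volume form is always the
residue of a form on a rational variety. To our knowledge, the question has
remained open, and no non-zero class of positive degree was known. We shall
show that the homology of $\Burn_\bullet$ maps onto the additive group $\C$ in
every sufficiently large odd degree.

The reason is that two faces may meet at an ``angle''. Let $(W,\Xi)$ have just
two faces, both copies of a variety $D$, with opposite forms. They cancel, and
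so $(W,\Xi)$ gives a cycle. However, the two copies may be attached to one
another along a divisor $F\subset D$ by a non-trivial birational automorphism
$\psi$ of $F$. If $\psi$ extended to $D$, this twist could be undone. We
construct $F$ and $\psi$ for which all extensions to varieties of one
dimension more can be described, and they turn out to be too few to undo it.
The sum of the twists, weighted by the volumes of the corners, is then an
analogue of the Dehn invariant of a polyhedron, and it vanishes on boundaries.
Birational automorphisms play a related part in the work of Zakharevich
\cite{Z} and of Lin and Shinder \cite{LS} on cutting and pasting varieties.

The extension question is classical in its own right. Gizatullin asked whether
every automorphism of a smooth quartic surface comes from a Cremona
transformation of $\PP^3$. Oguiso \cite{Og} found a K3 surface for which this
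fails in every smooth quartic embedding. Quartics of Picard rank two were then
treated in \cite{PQ,APZ}, and anticanonical K3 surfaces in Fano threefolds in
\cite{AGP}. In these works the surface is an anticanonical divisor. We remove
this restriction: our K3 automorphisms do not extend from any birational
model, whatever its degree and singularities, in any rationally connected
threefold.

The results are Theorems \ref{main} and \ref{K3}; their statements need only
Definition \ref{burn}. The geometric core is Proposition \ref{ext}, and a
reader who accepts it can pass from there to the proof in \ref{pf}. Theorem
\ref{main} uses the existence of good minimal models in all dimensions, proved
in the recent preprints \cite{OAI,HJL}. Theorem \ref{K3} needs only the
classical three-dimensional case. We do not compute the homology of
$\Burn_\bullet$ completely: the even degrees and the small odd degrees are left
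undecided.


\section{Definitions}

\begin{para}{Residues.}\label{res}
A rational top-degree form $\Omega$ on a variety $D$ is {\it logarithmic} if,
on some smooth projective model, it has at most simple poles along a simple
normal crossing divisor. We call this an {\it snc model}. By a {\it pole} of
$\Omega$ we mean a prime divisor on any smooth model along which $\Omega$ is
not regular, regarded as a valuation. A divisor which is exceptional over a
smooth variety is ruled. Hence the non-uniruled poles appear on every snc
model, and they are finite in number. If the polar divisor on an snc model is
smooth, there are no further poles.

We shall use two facts from the theory of polar chains
\cite[\S\S2.1, 2.4, 3]{KRT}. First, for a simple normal crossing divisor $V$ in
a smooth projective $W$, there is an exact sequence
\begin{equation}\label{seq}
H^0(W,K_W(V))\xrightarrow{\ \res\ }H^0(V,K_V)\longrightarrow H^1(W,K_W)\,,
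\end{equation}
whose last term vanishes if $W$ is rational of dimension at least two. For
$V=V_1\cup V_2$, a section of $K_V$ is a pair of forms on $V_1$ and $V_2$ with
at most simple poles, and opposite residues, along $V_1\cap V_2$. Secondly, let
$(D,\Omega)$ be an snc model of dimension $m+1$ and $\theta$ a holomorphic
$m$-form on $D$. The Stokes formula gives
\begin{equation}\label{stokes}
\sum_E\int_E\res_E\,\Omega\wedge\bar\theta=0\,,
\end{equation}
where $E$ runs over the components of the polar divisor.
\end{para}

\begin{defn}\label{burn}
{\rm\cite{CKT}} The group $\Burn_n$ is the free abelian group on the birational
classes $[W,\Xi]$ of $n$-dimensional varieties with a logarithmic $n$-form. Put
$\varepsilon=[{\rm pt},-1]$ and ${\bf T}=[\PP^1,dt/t]$. For an snc model with
polar components $D_i$, the boundary is
$$
\partial[W,\Xi]=\sum_{I\neq\varnothing}(-1)^{|I|-1}\,
[D_I,\res_{D_I}\Xi]\cdot{\bf T}^{|I|-1},\qquad D_I=\bigcap_{i\in I}D_i\,,
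$$
where the product is induced by the product of varieties.
\end{defn}

\noindent
One has $\partial^2=0$, $\partial\varepsilon=\varepsilon\partial$ and
$\varepsilon{\bf T}={\bf T}$. Call a homomorphism $\Burn_n\to\C$ {\it odd} if it
changes sign with the form. Odd homomorphisms, as well as multiplication by
$1-\varepsilon$, kill all multiples of ${\bf T}$ and all classes with zero
form. Therefore only the terms with $|I|=1$ will matter.

\begin{para}{Minimal models.}\label{mmp}
We use the terminology of \cite{Ko}. Let $Y$ be $\Q$-factorial and let $E$ be a
prime divisor such that the pair $(Y,E)$ is canonical. Then $E$ is normal, and
$Y$ is smooth at the codimension one points of $E$. Moreover,
$K_E=(K_Y+E)|_E$, and $E$ has canonical singularities. The next statement
combines \cite{BCHM}, the good minimal model theorem \cite{OAI,HJL}, and
termination with scaling \cite[Theorem 1.9]{Bi}.
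\end{para}

\begin{prop}\label{good}
Let $(Y,\Delta)$ be a projective $\Q$-factorial dlt pair with rational
coefficients. A $(K_Y+\Delta)$-minimal model program with scaling of an ample
divisor ends either with a Mori fibre space or with a model on which
$K+\Delta$ is semiample.
\end{prop}

\begin{para}{A lattice of rank two.}\label{lat}
Fix $r\geqslant2$. Let $\Lambda=\Lambda_{K3}\oplus\langle2-2r\rangle$ be the
Beauville--Bogomolov lattice of hyperk\"ahler manifolds of $K3^{[r]}$ type. We
use their standard theory, including the Torelli theorems and the surjectivity
of the period map \cite{Hu,Mar}, and two further facts. An automorphism of such
a manifold which acts trivially on $H^2$ is the identity \cite{Be,HT}. There is
a constant $c(r)$ such that, if the Picard lattice of a projective manifold of
this type has no class with $-c(r)\leqslant x^2<0$, then its ample cone is the
whole positive cone \cite{BHT}. Following Amerik and Verbitsky \cite{AV}, we
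produce automorphisms from a Picard lattice of rank two which represents no
small numbers.

Let $c>c(r)$ be a multiple of $3$, and let $N=\Z^2$ with the quadratic form
$$
2c\,(3x^2+13xy-5y^2)\,.
$$
It has signature $(1,1)$ and does not represent zero. The discriminant $229$
has class number three, and the reduced form $(3,13,-5)$ is not in the
principal cycle $(\pm1,15,\mp1)$. Its class thus has order three, so $N$ has no
isometry of determinant $-1$. The least positive solution of $t^2-229s^2=4$ is
$(227,15)$. Hence the isometries preserving a component of the positive cone
are the powers of
$$
u=\begin{pmatrix}16&75\\45&211\end{pmatrix}\equiv\id\pmod 3\,.
$$
No non-zero power of $u$ has an eigenvector in $N_\Q$.

Embed $N$ primitively in $\Lambda_{K3}\subset\Lambda$, and let
$L=N^\perp\subset\Lambda$. It has signature $(2,19)$. Let $\DD^\bullet$ be a
component of $\{z\in L_\C:(z,z)=0,\ (z,\bar z)>0\}$, and put
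$\DD=\DD^\bullet/\C^*$. Consider the isometries of $\Lambda$ which preserve
$\DD^\bullet$ and act on $N$ by a power of $u$. Their restrictions to $L$ form a
subgroup $\Gamma$ of finite index in $O(L)$. We claim that
\begin{equation}\label{minus}
-1\notin\Gamma\,.
\end{equation}
Suppose that $\gamma$ acts by $u^i$ on $N$ and by $-1$ on $L$. Since
$\Lambda_{K3}$ is unimodular, $\Lambda$ projects onto $N^*\supset\frac13N$. Given
$x\in N$, take $y\in\Lambda$ with projection $x/3$. Then
$(u^ix+x)/3=\gamma y+y\in N$. This gives $u^i\equiv-\id\pmod3$, which is false.

Fix $h\in N$ with $h^2>0$. An {\it $N$-polarization} of a manifold $X$ of
$K3^{[r]}$ type is a primitive isometric embedding $j:N\to\Pic\,X$ with $j(h)$
ample. We say that $X$ is {\it generic} if $j$ is onto.
\end{para}

\begin{lemma}\label{gen}
Let $X$ be generic.\\
(a) Every non-zero effective divisor on $X$ is ample.\\
(b) Let $X'$ be projective, with canonical singularities and $K_{X'}\sim_\Q0$.
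Then every birational map $X\rto X'$ is an isomorphism.\\
(c) The general fibres of a non-constant rational map from $X$ are of general
type, or finite.
\end{lemma}

\begin{proof}
An effective class pairs positively with all ample classes, so it lies in the
closure of the positive cone. It is not isotropic, which proves (a).

In (b), take a common resolution. Its discrepancy divisors over $X$ and over
$X'$ are effective and $\Q$-linearly equivalent, of Iitaka dimension zero, so
they coincide. The first contains every divisor exceptional over $X$. Hence
every prime divisor of $X'$ is a divisor of $X$. An ample divisor on $X'$ and
its pull-back to $X$ therefore have the same section ring. The pull-back is
ample by (a), and (b) follows.

For (c), which is a case of a result of \cite{AC}, resolve the map by
$\mu:\tilde X\to X$. By (a), the pull-back of a general hyperplane section of
the target has the form $\mu^*A-G$, with $A$ ample and $G\geqslant0$ exceptional.
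So $G$ is big on a general fibre. The same holds for $K_{\tilde X}$, which is
effective and contains all exceptional divisors.
\end{proof}

\begin{para}{The universal family.}\label{fam}
The pairs $(X,j)$ form a smooth separated Deligne--Mumford stack of finite type
and of dimension $19$. Choose a component whose members admit an isometry
$H^2(X,\Z)\simeq\Lambda$ carrying $j$ to the given inclusion of $N$. We may
assume that the periods lie in $\DD^\bullet$. An automorphism of a very general
pair acts trivially on $N$ and by $\pm1$ on $L$, so it is the identity by
(\ref{minus}). Thus a dense open part $M$ of our component is a variety. It
carries a universal family
$$
F\to M\,,\qquad m:=\dim F=19+2r\,.
$$

The operation $j\mapsto j\circ u$ is defined on generic pairs and permutes the
finitely many components of the stack. Let $u^a$, $a>0$, generate the
stabilizer of our component. Then
$$
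\psi:(X,j,x)\mapsto(X,j\circ u^a,x)
$$
is a birational automorphism of $F$. A suitable power of $u$, extended by the
identity on $L$, is an isometry of $\Lambda$ which belongs to the monodromy
group, since that group has finite index. It preserves the Hodge structure and
the ample cone of a generic $X$. By the Torelli theorem it comes from an
automorphism. Consequently, some positive power $\varphi$ of $\psi$ is the
identity on $M$, and it acts on the Picard lattice of a generic fibre by a
non-zero power of $u$. In particular $\psi$ has infinite order, and
\begin{equation}\label{noinv}
\mbox{\it no non-zero class in $N_\Q$ is fixed by a non-zero power of $\varphi$.}
\end{equation}
\end{para}


\section{Burnside homology and extension of automorphisms}

Let $E$ be a prime divisor in a normal variety $D$. We say that $g\in\Bir(D)$
{\it preserves} $E$ if it fixes the corresponding valuation. It then induces a
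birational automorphism $g|_E$ of $E$. Both of our results come from an analysis
of such maps.

\begin{theo}\label{main}
For every sufficiently large odd $n$ there is a surjective homomorphism
$$
\delta:H_n(\Burn_\bullet,\partial)\twoheadrightarrow\C\,.
$$
Every value is attained on a cycle $[\PP^n,\Xi]-[\PP^n,-\Xi]$.
\end{theo}

\begin{theo}\label{K3}
There are projective K3 surfaces $S$ with ${\rm Aut}\,S\simeq\Z$ and with the
following property. Let $D$ be a smooth projective rationally connected
threefold, and let $E\subset D$ be any surface birational to $S$. Then every
birational automorphism of $D$ which preserves $E$ induces the identity on $E$.
\end{theo}

\noindent
We begin by providing $F$ with volume forms. The passage from modular forms to
volume forms on a universal family is well known; see \cite{Ma2} for K3
surfaces. We need a bound on the weight which does not depend on the group.

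\begin{lemma}\label{forms}
There is an absolute constant $r_0$ such that, for $r\geqslant r_0$, a smooth
projective model of $F$ carries $\psi$-invariant holomorphic $m$-forms whose
ratios generate a subfield of $\C(M)$ of transcendence degree $19$.
\end{lemma}

\begin{proof}
Let $G$ be the adjoint group of $O(2,19)$ acting on $\DD$. By (\ref{minus}),
$\Gamma$ embeds in $G$ as a discrete subgroup. By the Kazhdan--Margulis theorem
\cite{KM}, there is an open neighbourhood $U$ of $1\in G$ such that every
discrete subgroup has a conjugate meeting $U$ only in $1$. It follows that there
are an absolute constant $\epsilon_0>0$ and a point $[z_0]\in\DD$ which every
$\gamma\neq1$ in $\Gamma$ moves by at least $\epsilon_0$. Indeed, let $Q\subset G$
be the compact set of elements moving a base point by at most $3$. A conjugate
as above has a uniformly bounded number of elements in $Q$. For
$\gamma\in Q\setminus U$, the volume of the set of points of the unit ball moved
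by less than $\epsilon_0$ tends to zero with $\epsilon_0$, uniformly in $\gamma$.
For small $\epsilon_0$ these sets cannot cover the ball.

Write $|z|^2=(z,\bar z)$, take $|z_0|=1$, and put
$\beta(z)=|z|/|(z,\bar z_0)|$. In the bounded realization of $\DD$ centred at
$[z_0]$, the function $\beta^2$ is the generic norm. It is at most $1$, equals $1$
only at the centre, and tends to zero at the boundary. Its logarithm is Lipschitz
for the invariant metric, and $\beta^{38}$ times the invariant measure is
Lebesgue measure. Since the balls of radius $\epsilon_0/2$ about the points of
$\Gamma[z_0]$ are disjoint, we get $\sum_\gamma\beta(\gamma z)^{38}\leqslant C$
for all $z$, with an absolute constant $C$.

For $w\in L_\C$, the function $(z,w)/(z,\bar z_0)$ is bounded on $\DD$. Hence, for
$k=19+r\geqslant38$, the Poincar\'e series
$$
f_w(z)=\sum_{\gamma\in\Gamma}\det\gamma\;
\frac{(\gamma z,w)}{(\gamma z,\bar z_0)^{k+1}}
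$$
converges, and $|z|^k|f_w(z)|$ is bounded. The function $f_w$ is homogeneous of
degree $-k$, and $f_w(\gamma z)=\det\gamma\cdot f_w(z)$. There are absolute
constants $\beta_2<\beta_1<1$ such that $\beta(z)>\beta_1$ and
$\beta(\gamma z)<\beta_2$ for all $\gamma\neq1$, on a ball of fixed radius about
$[z_0]$. On this ball
$$
(z,\bar z_0)^kf_w(z)=\frac{(z,w)}{(z,\bar z_0)}
+O\big((\beta_2/\beta_1)^k\big)\,,
$$
uniformly for $w$ of length one in the positive definite norm attached to $z_0$.
So, for $k$ greater than an absolute constant, the ratios of the $f_w$ define an
immersion near $[z_0]$.

Let $dz$ be the $19$-form on $\DD^\bullet$ obtained by taking the residue of a
constant volume form of $L_\C$ along the quadric and contracting with the Euler
field. It is homogeneous of degree $19$ and transforms by $\det\gamma$. Let
$\sigma$ be a relative symplectic form over a small open set of $M$, with period
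$z$. The $m$-form
$$
f_w(z)\,dz\wedge\sigma^r
$$
does not change if $\sigma$ is rescaled or $z$ is replaced by $\gamma z$. It is
therefore defined on all of $F$ and invariant under $\psi$. Its squared $L^2$ norm
is a constant multiple of $\int_M|z|^{2k}|f_w|^2$. This is finite, since the
period map $M\to\Gamma\backslash\DD$ is algebraic and quasi-finite, and its target
has finite volume. A square integrable holomorphic volume form extends to any
smooth compactification.
\end{proof}

\begin{para}{Markings.}\label{mark}
From now until \ref{pfK3} we take $r\geqslant r_0$ and fix a non-zero
$\psi$-invariant holomorphic form $\omega_0$ as in Lemma \ref{forms}.

A {\it marking} of an $m$-dimensional variety $E$ is a rational map
$\pi:E\rto F$ which is birationally equivalent to the projection
$M'\times_MF\to F$, for some dominant generically finite $M'\to M$. If $E$ has a
marking, we call it {\it special}. A special variety is not uniruled. By Lemma
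\ref{forms}, the field $\C(M')$ is the algebraic closure in $\C(E)$ of the field
generated by ratios of canonical forms. Thus $E\rto M'$ is the Iitaka fibration
and does not depend on $\pi$.

By Lemma \ref{gen}(b), two markings define the same smooth family over an open
part of $M'$. The two $N$-polarizations differ by a power of $u$, and in fact of
$u^a$, as both lie in our component. So the markings of $E$ are exactly the maps
$\psi^k\circ\pi$, $k\in\Z$, and these are distinct. We obtain a homomorphism
$$
k_E:\Bir(E)\to\Z\,,\qquad \pi\circ g=\psi^{k_E(g)}\circ\pi\,.
$$
If $k_E(g)\neq0$, then some power of $g$ is the identity on $M'$ and acts on the
fibres as a non-zero power of $\varphi$. For a logarithmic form $\omega$ on a
special $E$, put
$$
\ell(E,\omega)=\int_E\omega\wedge\overline{\pi^*\omega_0}\,.
$$
The integral converges, since simple poles are integrable, and it does not
depend on $\pi$.

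The next two lemmas describe a convenient model of a variety containing $E$. We
keep the letter $E$ for all birational transforms of this divisor.
\end{para}

\begin{lemma}\label{model}
Let $E$ be a non-uniruled prime divisor in a smooth projective variety $D$. There
is a projective $\Q$-factorial birational model $Y$ of $D$, containing $E$ as a
divisor, such that $(Y,E)$ is canonical and one of the following holds.
\begin{description}
\item{\rm(I)} There is a Mori fibre space $Y\to R$ with general fibre $\Phi$. The
divisors $-K_\Phi$ and $E_\Phi=E|_\Phi$ are ample. If $\dim\Phi=1$, then $E\to R$
has degree at most two. If $\dim\Phi\geqslant2$, then $E_\Phi$ is irreducible,
with canonical singularities and $K_{E_\Phi}\sim_\Q0$.
\item{\rm(II)} For some rational $\tau\in(0,1)$, both $K_Y+E$ and $K_Y+(1-\tau)E$
are semiample.
\end{description}
\end{lemma}

\begin{proof}
Blow up so that $E$ is smooth; then $(D,E)$ is canonical. Run the $(K+E)$-program
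of Proposition \ref{good}. It contracts only uniruled divisors, so $E$ survives
and the pair stays canonical.

Suppose that it ends with $K+E$ semiample. Let $i(K+E)$ be Cartier, choose
$\tau<1/(2i\dim D+1)$, and run the program for
$$
K+(1-\tau)E=(1-\tau)(K+E)+\tau K\,.
$$
A negative extremal ray is $K$-negative, so it contains a curve $C$ with
$-K\cdot C\leqslant2\dim D$. Then $0\leqslant(K+E)\cdot C<1/i$, and hence
$(K+E)\cdot C=0$. Each step is thus crepant for $(Y,E)$ and keeps $i(K+E)$ Cartier
and semiample. We arrive either at (II) or at a Mori fibre space on whose fibres
$K+E\sim_\Q0$.

It remains to consider a Mori fibre space on whose fibres $-(K+E)$ is ample or
$\Q$-trivial. If $E$ were vertical, it would be a union of fibres and hence
uniruled. So $E$ and $-K$ are relatively ample. For $\dim\Phi=1$ we get
$E\cdot\Phi\leqslant2$. For $\dim\Phi\geqslant2$, the divisor $E_\Phi$ is connected
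and normal, with canonical singularities. It is not uniruled, so $-K_{E_\Phi}$
cannot be ample. Therefore $K_{E_\Phi}\sim_\Q0$.
\end{proof}

\begin{lemma}\label{fibr}
Let $(Y,E)$ be as in case {\rm(II)}. Assume that $E$ is birational to
$M'\times_MF$, where $M'$ is either dominant and generically finite over $M$, or a
very general point of $M$. Let $g\in\Bir(Y)$ preserve $E$, and let some power of
$g|_E$ act fibrewise as a non-zero power of $\varphi$.

Then there is a $g$-equivariant fibration $f:Y\to B$ such that $f(E)$ is a divisor,
$E=f^{-1}(f(E))$, and $E\to f(E)$ is birationally the map $E\rto M'$. Over a
neighbourhood of the generic point of $f(E)$, the map $f$ is a smooth
$N$-polarized family extending the given one.
\end{lemma}

\begin{proof}
{\it The fibration.} Resolve $g$ by $p,q:\tilde Y\to Y$, with $q=g\circ p$. Let
$\tilde E$ be the common strict transform of $E$. For $t=1$ and $t=1-\tau$, the
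divisor $K_{\tilde Y}+t\tilde E$ is the sum of the nef divisor $p^*(K_Y+tE)$ and an
effective $p$-exceptional divisor. The same holds for $q$. The negativity lemma
gives $p^*(K_Y+tE)=q^*(K_Y+tE)$ for both values of $t$. Hence
\begin{equation}\label{crep}
p^*K_Y=q^*K_Y\,,\qquad p^*E=q^*E\,.
\end{equation}
Let $f:Y\to B$ be the fibration defined by the sum of our two semiample divisors.
It contracts exactly the curves on which both $K_Y$ and $E$ vanish. By
(\ref{crep}), $g$ descends to an automorphism of $B$. Both semiample divisors come
from $B$, so $E$ is the pull-back of an effective $\Q$-Cartier divisor. Thus $f(E)$
is a divisor and $E=f^{-1}(f(E))$.

The divisor $K_E$ is semiample, and its fibration is birationally $E\rto M'$. By
Lemma \ref{gen}(b), a very general fibre $X$ of it is isomorphic to the
corresponding fibre of $F$. So $E$ contains $M'\times_MF$, after $M'$ is shrunk. By
(\ref{crep}), the class of $E|_X$ in $N_\Q$ is fixed by a non-zero power of
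$\varphi$. It vanishes by (\ref{noinv}). Since $(K_Y+E)|_X$ vanishes too, $f$
contracts $X$. Conversely, a curve in $E$ contracted by $f$ is $K_E$-trivial. Hence
$X$ is a fibre of $E\to f(E)$, over a very general point $b$.

{\it Smoothness.} Take a small polydisc in $B$ about $b$, on which $f(E)$ is given
by a coordinate $s$. Write ${\rm div}(f^*s)=eE$. Over this polydisc, let $Y_1$ be
the normalized base change obtained by extracting $s^{1/e}$, and let $E_1$ be the
preimage of $E$. The map $Y_1\to Y$ is \'etale over the smooth locus of $Y$. So
$(Y_1,E_1)$ is plt, and $E_1$ is normal. By \ref{mmp}, the map $E_1\to E$ is
\'etale in codimension one. Over the polydisc $E$ is smooth and simply connected,
so $E_1$ consists of $e$ disjoint copies of $E$. But $Y_1$ has connected fibres
over its base. Hence $e=1$. Thus $E$ is a smooth Cartier divisor near $X$, and
both $Y$ and $f$ are smooth along $X$.

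{\it The polarization.} Replace $g$ by a power acting fibrewise on $E$. Let $A$ be
a general very ample divisor on $Y$, and $A'$ its strict transform under $g^{-1}$.
The map $g$ induces birational maps between general fibres of $f$, and such maps
preserve the Beauville--Bogomolov form. So $A$ and $A'$ have the same square on a
general fibre, and hence also on $X$. On the other hand, $g$ is a local isomorphism
at the generic point of $E$. As $A$ is general, this gives
$$
A'|_X=(g|_X)^*(A|_X)+Z\,,\qquad Z\geqslant0\,.
$$
If $Z\neq0$, it is ample by Lemma \ref{gen}(a), and then $(A'|_X)^2>(A|_X)^2$. So
$Z=0$. No non-zero power of $u$ has a rational eigenvector, so $A|_X$ and $A'|_X$
span $N_\Q$. All classes of $N$ are therefore monodromy invariant and remain of type
$(1,1)$ on the smooth fibres of $f$. Ampleness of $h$ is an open condition.
\end{proof}

\begin{prop}\label{ext}
Let $D$ be a smooth projective variety of dimension $m+1$, and $E\subset D$ a prime
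divisor with a marking $\pi$. Let $g\in\Bir(D)$ preserve $E$, and suppose that
$k=k_E(g|_E)\neq0$. Then there is a unique rational map $\rho:D\rto F$ such that
$$
\rho|_E=\pi\,,\qquad\rho\circ g=\psi^k\circ\rho\,.
$$
\end{prop}

\begin{proof}
Pass to the model $Y$ of Lemma \ref{model}.

Consider case (I), and suppose first that $\dim\Phi\geqslant2$. Ratios of canonical
forms of $E$ are constant on $E_\Phi$. So $E\rto M'$ factors through $R$, and a very
general fibre $X$ is fibred by varieties birational to the $E_\Phi$. These have
Kodaira dimension zero and positive dimension. By Lemma \ref{gen}(c), $E_\Phi$ is
birational to $X$. Its singularities are rational, so $H^2(E_\Phi,\OO)\neq0$. Now
take the exact sequence
$$
H^2(\Phi,\OO)\to H^2(E_\Phi,\OO)\to H^3(\Phi,\OO(-E_\Phi))\,.
$$
The variety $\Phi$ is a klt Fano variety of dimension $2r+1>3$, and $E_\Phi$ is
ample. Both outer terms vanish by the Kawamata--Viehweg theorem, a contradiction.

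Therefore $\Phi=\PP^1$, and $E\to R$ has degree one or two. In the second case, the
covering involution lies in the kernel of $k_E$, since $\Z$ has no torsion. In both
cases $\pi$ factors through $R$. Let $\rho$ be the composition $Y\to R\rto F$. The
variety $R$ is generically finite over $F$ and so is not uniruled. Hence $Y\to R$ is
the maximal rationally connected fibration, and $g$ descends to $R$. The maps
$\rho\circ g$ and $\psi^k\circ\rho$ factor through $R$ and agree on $E$. They are
therefore equal.

In case (II), Lemma \ref{fibr} gives a classifying map $B\rto M$, and with it a map
$\rho:Y\rto F$ extending $\pi$. The classifying map is dominant, so very general
fibres of $f$ are generic. By Lemma \ref{gen}(b), $g$ maps them isomorphically to
one another. As in \ref{mark}, it follows that
$\rho\circ g=\psi^{k'}\circ\rho$ for some $k'$. Restriction to $E$ shows that $k'=k$.

For uniqueness, suppose that $\rho_1\neq\rho_2$ are two such maps. They give
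homomorphisms from $\C(F)$ to the local ring of $D$ along $E$ which agree modulo its
maximal ideal $\mathfrak m$. Let $i\geqslant1$ be the greatest integer such that
they agree modulo $\mathfrak m^i$. Their difference is a non-zero derivation
$\C(F)\to\mathfrak m^i/\mathfrak m^{i+1}$. It extends uniquely to $\C(E)$ and
defines a rational field of tangent lines on $E$, invariant under $g|_E$.

Work on the model $E=M'\times_MF$, restrict this field to a very general fibre $X$,
and saturate. We get an invertible subsheaf of $T_E|_X$, invariant under a non-zero
power of $\varphi$. By (\ref{noinv}) it is trivial, so $T_E|_X$ has a non-zero
section. Consider, however, the sequence
$$
0\to T_X\to T_E|_X\to\OO_X\otimes T_{M'}\to0\,.
$$
We have $H^0(X,T_X)=0$. The connecting map $T_{M'}\to H^1(X,T_X)$ is the
Kodaira--Spencer map, which is injective because $M'$ is generically \'etale over
the moduli space. Hence $H^0(X,T_E|_X)=0$, a contradiction.
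\end{proof}

\begin{para}{Framings.}
Let $\Omega$ be a logarithmic form on a variety $D$ of dimension $m+1$. A
{\it framing} $\fa$ of $(D,\Omega)$ is a choice of a marking $\fa_E$ for each of its
finitely many special poles $E$. For two framings put
$$
\langle\fa,\fb\rangle=\sum_En_E\,\ell(E,\res_E\Omega)\,,
\qquad\mbox{where}\quad\fa_E=\psi^{n_E}\circ\fb_E\,.
$$
Clearly $\langle\fa,\fb\rangle+\langle\fb,\fb'\rangle=\langle\fa,\fb'\rangle$, and the
bracket changes sign with $\Omega$.
\end{para}

\begin{prop}\label{rec}
If $g\in\Bir(D)$ and $g^*\Omega=\Omega$, then $\langle g^*\fa,\fa\rangle=0$ for every
framing $\fa$.
\end{prop}

\begin{proof}
The map $g\mapsto\langle g^*\fa,\fa\rangle$ is a homomorphism to $\C$. We may thus
replace $g$ by a power which preserves every non-uniruled pole. Take $D$ to be an snc
model. We have to prove that
\begin{equation}\label{sum}
\sum_{E\in{\cal S}}k_E(g|_E)\,\ell(E,\res_E\Omega)=0\,,
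\end{equation}
where ${\cal S}$ is the set of special poles with $k_E(g|_E)\neq0$.

Take $E\in{\cal S}$ with a marking, and let $k$ and $\rho$ be as in Proposition
\ref{ext}. Let ${\cal S}(E)$ be the set of polar components which dominate $F$ under
$\rho$. A change of marking replaces $\rho$ by $\psi^i\circ\rho$ and does not affect
this set.

Let $E'\in{\cal S}(E)$. It is not uniruled, so $g$ preserves it. The generically
finite map $\rho|_{E'}$ intertwines $g|_{E'}$ with $\psi^k$. The part of its branch
divisor which dominates $M$ is then invariant under $\psi^k$, and so it is empty by
(\ref{noinv}). By purity, the normalization of $F$ in $\C(E')$ is \'etale over the
preimage of an open part of $M$. The fibres of $F$ are simply connected, so this
cover is pulled back from the base. In other words, $\rho|_{E'}$ is a marking, and
$k_{E'}(g|_{E'})=k$. By the uniqueness in Proposition \ref{ext}, we have
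${\cal S}(E')={\cal S}(E)$.

Thus the sets ${\cal S}(E)$ form a partition of ${\cal S}$, and the coefficients in
(\ref{sum}) are constant on each part. The holomorphic $m$-form
$\theta=\rho^*\omega_0$ restricts to zero on the polar components outside
${\cal S}(E)$. Formula (\ref{stokes}) now says that the contribution of ${\cal S}(E)$
to (\ref{sum}) is zero.
\end{proof}

\noindent
A {\it cylinder} is a pair $(Z\times\PP^1,\omega\wedge dt/t)$, where $Z$ is special and
$\omega\neq0$ is logarithmic. Its only non-uniruled poles are $Z\times0$ and
$Z\times\infty$. A {\it product framing} gives both of them the same marking of $Z$.

\begin{lemma}\label{angle}
There is a complex-valued birational invariant $\alpha(D,\Omega,\fb)$ of framed pairs
of dimension $m+1$ such that\\
(a) $\alpha(D,\Omega,\fb)-\alpha(D,\Omega,\fb')=\langle\fb,\fb'\rangle$;\\
(b) $\alpha(D,-\Omega,\fb)=-\alpha(D,\Omega,\fb)$;\\
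(c) $\alpha$ vanishes on pairs without special poles and on cylinders with a product
framing.
\end{lemma}

\begin{proof}
In each birational class of pairs choose a representative with a framing $\fa$. If the
class contains a cylinder, choose a cylinder with a product framing. Put
$\alpha_0(D,\Omega,\fb)=\langle\fb,\chi^*\fa\rangle$, where $\chi$ is any birational
equivalence of $(D,\Omega)$ with its representative. By Proposition \ref{rec}, this does
not depend on $\chi$. Property (a) for $\alpha_0$ is clear.

A birational equivalence of cylinders descends to their non-uniruled bases, so it takes
product framings to product framings. The bracket of two product framings is zero,
because the residues at the two ends are opposite. This gives (c) for $\alpha_0$. The
function
$\alpha(D,\Omega,\fb)=\frac12\big(\alpha_0(D,\Omega,\fb)-\alpha_0(D,-\Omega,\fb)\big)$ has
all three properties.
\end{proof}

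\begin{defn}\label{dehn}
Let $(W,\Xi)$ be an snc model of dimension $m+2$, with polar components $D_i$. Choose a
marking of every special component of every $D_i\cap D_j$. This gives a framing $\fb_i$
of each $(D_i,\res_{D_i}\Xi)$. The Dehn invariant of $(W,\Xi)$ is
$$
\delta(W,\Xi)=\sum_i\alpha(D_i,\res_{D_i}\Xi,\fb_i)\,.
$$
\end{defn}

\begin{prop}\label{cocycle}
The Dehn invariant defines an odd homomorphism $\delta:\Burn_{m+2}\to\C$, and
$\delta\circ\partial=0$.
\end{prop}

\begin{proof}
The two repeated residues on a component of $D_i\cap D_j$ are opposite. By Lemma
\ref{angle}(a), a change of its marking alters the $i$-th and the $j$-th terms by opposite
amounts. So $\delta$ does not depend on the markings. It is odd by Lemma \ref{angle}(b).

By weak factorization \cite{AKMW}, two snc models are connected by blow-ups and blow-downs
whose smooth centres have normal crossings with the polar divisor. Consider one blow-up.
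If its exceptional divisor is not a pole, the polar components and their intersections
with non-zero residue change only birationally, and $\delta$ is unchanged. If it is a pole,
the centre is a stratum $Z$ of the polar divisor. The new component is then birational to
the product of $Z$ and a torus, with the product form. It has no special poles unless $Z$
has codimension two and is special. In that case it is a cylinder inserted between two old
components. Give both of its ends the marking of $Z$. In either case the new term vanishes
by Lemma \ref{angle}(c), and the old terms remain the same. Thus $\delta$ is a birational
invariant.

Now let $(V,\Theta)$ be an snc model of dimension $m+3$, with polar components $W_i$. Mark
the special components of the triple intersections. Since $\delta$ is odd,
$$
\delta\,\partial[V,\Theta]=\sum_i\delta(W_i,\res_{W_i}\Theta)
=\sum_{i\neq j}\ \sum_{D\subset W_i\cap W_j}
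\alpha(D,\res_D\,\res_{W_i}\Theta,\fb_D)\,,
$$
where $D$ runs over the components. Each $D$ occurs twice, with the same framing and
opposite forms. The sum is zero by Lemma \ref{angle}(b).
\end{proof}

\begin{para}{Proof of Theorem \ref{main}.}\label{pf}
Let $n=m+2=21+2r$, with $r\geqslant r_0$. By Proposition \ref{cocycle}, $\delta$ descends
to $H_n$. It remains to construct cycles on which it takes all values.

Choose generators $x_1,\dots,x_{m+1}$ of $\C(F)$ such that the first $m$ form a
transcendence basis and $x_{m+1}\neq0$. They realize $F$ birationally as a hypersurface
$\{s=0\}\subset\C^{m+1}$. Let $D$ be a smooth projective model of $\C^{m+1}$ in which the
transform of this hypersurface, still denoted by $F$, is smooth. By (\ref{seq}), there is a
logarithmic form $\Omega$ on $D$ whose only pole is $F$, with residue $\omega_0$.

We map $D$ to $\C^{m+2}$ in two ways. The first map is $\iota_1=(x_1,\dots,x_{m+1},0)$. Let
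$Z$ be the closure of $\iota_1(F)$. The second map will have the form
$$
\iota_2=(y_1,\dots,y_{m+1},s)\,,\qquad y_i\in\OO_{D,F}\,,\quad y_i|_F=\psi^*x_i\,,
$$
so that $\iota_2|_F=\iota_1\circ\psi$. Choose the lifts $y_1,\dots,y_m$ arbitrarily.
Together with $s$ they form a transcendence basis of $\C(D)$. Let
$P=\C[y_1,\dots,y_m,s]_{(s)}$, and let $P'$ be its integral closure in $\C(D)$. The ring $P'$
is semilocal, and $\OO_{D,F}=P'_{\mathfrak p}$ for one of its maximal ideals $\mathfrak p$.
Take $y_{m+1}\in P'$ with residue $\psi^*x_{m+1}$ at $\mathfrak p$ and residue zero at the other
maximal ideals. After adding a general constant multiple of $sw$, where $w\in P'$ is a
primitive element, we may assume that $y_{m+1}$ is primitive too.

Then $\iota_2$ is birational onto a hypersurface. Moreover, $\mathfrak p$ is the only prime of
$P'$ over $\mathfrak p\cap P[y_{m+1}]$. The two primes have the same residue field, and $s$
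generates the maximal ideal of $P'_{\mathfrak p}$. By Nakayama's lemma, the two local rings
coincide. So the image of $\iota_2$ is smooth at the generic point of $Z$. It is transverse
there to the image of $\iota_1$, because the last coordinate restricts to the uniformizer $s$.

Take a log resolution $W\to\PP^{m+2}$ of the union of the two hypersurfaces which is an
isomorphism at the generic point of $Z$. Let $D_1$ and $D_2$ be their strict transforms. Both
are smooth models of $D$. Put the form $\Omega$ on $D_1$ and the form $-\Omega$ on $D_2$. Each
has a pole only along $Z$. Their residues there are opposite, since $\psi^*\omega_0=\omega_0$.
They therefore define a section of $K_{D_1\cup D_2}$. As $W$ is rational, (\ref{seq}) gives a
logarithmic form $\Xi$ on $W$ with polar divisor $D_1\cup D_2$ and with these residues.

For $\lambda\in\C^*$, the boundary $\partial[W,\lambda\Xi]$ equals
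$(1+\varepsilon)[D,\lambda\Omega]$ modulo multiples of ${\bf T}$. Hence
$$
z_\lambda=(1-\varepsilon)[W,\lambda\Xi]=[\PP^n,\lambda\Xi]-[\PP^n,-\lambda\Xi]
$$
is a cycle. Mark $Z$ by $\iota_1^{-1}$. The induced marking of $F$ is the identity on $D_1$,
and it is $\psi$ on $D_2$. By Lemma \ref{angle},
$$
\delta(W,\lambda\Xi)=\alpha(D,\lambda\Omega,\id)-\alpha(D,\lambda\Omega,\psi)
=-\ell(F,\lambda\omega_0)\,.
$$
Thus $\delta(z_\lambda)=-2\lambda\int_F\omega_0\wedge\bar\omega_0$. The integral is non-zero, so
every non-zero complex number is attained. The zero form gives the value zero. $\blacksquare$
\end{para}

\begin{para}{Proof of Theorem \ref{K3}.}\label{pfK3}
We now take $r=1$ and $\Lambda=\Lambda_{K3}$. The lattice $N$ has no classes of square $-2$.
Everything in \ref{lat}--\ref{fam} holds with the same proofs, with $18$ in place of $19$. So
does Lemma \ref{fibr} when $M'$ is a point, since that case makes no use of Lemma \ref{forms}.

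We impose two conditions on $c$. Fano threefolds with canonical singularities form a bounded
family \cite{KMMT}. So there are integers $i$ and $v$ such that $iK_Y$ is Cartier and
$(-K_Y)^3\leqslant v$ for all of them. We require $c>i^2v$. Next, $M$ is birational to the
quotient of $\DD$ by the stable orthogonal group of $L$. The lattice $L$ is even, of signature
$(2,18)$. Its discriminant group has two generators, so $L$ contains two orthogonal hyperbolic
planes. By a theorem of Ma \cite{Ma1}, this quotient is of general type for all but finitely
many such lattices. We take $c$ so large that $M$ is of general type.

Let $S$ correspond to a very general point of $M$. No rational curve passes through this point.
By (\ref{minus}) and the Torelli theorem, ${\rm Aut}\,S$ is a non-trivial subgroup of
$\langle u\rangle$, so it is infinite cyclic. Suppose that $D$, $E$ and $g$ are as in the
theorem, with $g|_E\neq\id$. Apply Lemma \ref{model}.

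Consider case (I). If $\dim\Phi=1$, then $E\to R$ is birational, because $S$ has no
involutions. So the rationally connected $Y$ dominates a K3 surface, which is impossible. If
$\dim\Phi=2$, then $S$ has a rational fibration by elliptic curves, contrary to Lemma
\ref{gen}(c). If $\dim\Phi=3$, then $Y$ is a Fano threefold with canonical singularities and
$E\equiv-K_Y$. By Lemma \ref{gen}(b), $E\simeq S$. The line bundle $iK_Y|_E$ has square
$i^2(-K_Y)^3$, which is positive and less than $c$. But every square in $N$ is divisible by $c$.

In case (II), Lemma \ref{fibr} gives a fibration of $Y$ over a curve $B$ by $N$-polarized K3
surfaces, one of which is $S$. The curve $B$ is rational, since $Y$ is rationally connected. The
classifying map $B\rto M$ is therefore constant. Then $Y$ is birational to $S\times B$, which is
not rationally connected. This contradiction completes the proof. $\blacksquare$
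\end{para}


\end{document}
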